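# Plane spanners of maximum degree three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite point set in the plane has a plane straight-line spanner of maximum degree 3 and constant stretch. The best previous degree bound was 4, and degree 2 is impossible.

## 1. Introduction

A straight-line graph on a finite set $P\subset\mathbb R^2$ is a *$t$-spanner* if any $p,q\in P$ are joined by a path of length at most $t|pq|$. It is *plane* if edges meet only at common endpoints and no edge passes through a vertex. Whether plane $O(1)$-spanners of maximum degree 3 always exist is a well-known open problem [1, 3, 6].

**Previous results.**

- Degree 3 is necessary, already for a square grid (see [1]).
- If crossings are allowed, degree 3 suffices, by Das and Heffernan [8], after Salowe [12] obtained degree 4.
- Bose, Gudmundsson and Smid [5] gave the first plane spanners of bounded degree. The degree was eventually lowered to 6 [2], and then to 4 by Bonichon, Kanj, Perković and Xia [3]. Kanj, Perković and Türkoğlu [10] obtained degree 4 with stretch 20.
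- Plane spanners of degree 3 were known for convex position, for rectangular grids, and when Steiner points are allowed [1, 10].

**Theorem 1.** *There is an absolute constant $t$ such that every finite set $P\subset\mathbb R^2$ has a plane $t$-spanner of maximum degree at most 3.*

No Steiner points are used and no general position is assumed. The constant is very large, and we do not estimate it.

**Method.** We start from the idea of Bose, Carmi, Collette and Smid [4] that the empty homothets of *any* convex shape yield planarity, empty "diamonds" in the sense of Das and Joseph [9], and short one-sided paths. We use their theorem:

> For every compact convex set $C$ with nonempty interior there is a constant $t_C$ such that the Delaunay graph of any finite set, with respect to the convex distance function of $C$, is a plane $t_C$-spanner.

We take $C$ to be a regular hexagon, because the one-sided paths under its flat triangles are Lipschitz graphs.

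We triangulate only a subset of $P$, whose members have many spare points nearby. Representatives of this kind also appear in [8, 12]. The triangulation is turned into a partition of the plane into fat convex *rooms*, each attached to a point of $P$, with three rooms per such point. A path through each room collects its points. Finally, a matching joins paths that come close to each other, much as two convex chains are joined in [1].

**Conventions.** We fix constants
$$1\gg\kappa\gg\varphi\gg\delta\gg\psi\gg\alpha\gg\beta\gg\eta\gg\lambda>0,$$
each sufficiently small in terms of the earlier ones. The symbols $O(\cdot)$ and $\Omega(\cdot)$ hide numerical constants independent of these. The symbols $\lesssim,\gtrsim,\asymp$ hide constants that may depend on those used so far, but never on $P$.

## 2. Cores

Let $D$ be an integer, determined at the end of Section 4, that depends only on $\kappa,\dots,\beta$. For $p\in P$, let $r(p)$ be the least value of $|pA_1|$ over all sequences $A_1,\dots,A_D\in P\setminus\{p\}$ with $|pA_{i+1}|\le\lambda|pA_i|$. Put $r(p)=\infty$ if there is no such sequence.

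Scan the points with finite $r$ in order of increasing $r$. Make $p$ a *core* if no earlier core is within distance $r(p)/\lambda$. Then distinct cores satisfy
$$|BB'|>r(B)/\lambda. \tag{1}$$
Let $h(x)$ be the distance from $x$ to the nearest core.

**Lemma 2.** *There is a constant $K$ such that $|P|<K$ if there are no cores, and otherwise the disk of radius $h(x)/2$ about any $x$ contains fewer than $K$ points of $P$.*

*Proof.* Let $X_0\subseteq P$ have at least $K=2(100/\lambda^2)^D$ points. Using a grid and the pigeonhole principle, find $X_0\supseteq\dots\supseteq X_D$ with $|X_D|\ge2$ and $\operatorname{diam}X_{i+1}\le\frac\lambda4\operatorname{diam}X_i$. Take $p\in X_D$, and let $A_i$ be the point of $X_i$ farthest from $p$. This sequence shows that $r(p)\le\frac\lambda4\operatorname{diam}X_0$.

So some core lies within $\frac14\operatorname{diam}X_0$ of $p$. If $X_0$ lay in the stated disk, that core would be within $3h(x)/4$ of $x$, which is impossible. ∎

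If $|P|<K$, some orthogonal projection onto a line shrinks all distances in $P$ by a factor at most $O(K^2)$. The path in the order of this projection proves the theorem. So assume that cores exist. By covering with small disks, Lemma 2 gives, for each constant $M$:
$$\text{a disk of radius }Ms\text{ contains }\lesssim1\text{ points }p\in P\text{ with }h(p)\ge s. \tag{2}$$
This remains true when $h$ decreases later.

To avoid an outer face, add *dummy* cores at the points of a square lattice whose spacing is enormous compared with $\operatorname{diam}P$, placed so that $P$ is near the centre of a lattice square. The original cores are called *real*. Move all cores by arbitrarily small amounts into general position. Section 5 moves the real ones back.

## 3. The hexagon triangulation

The Delaunay graph of the cores with respect to the regular hexagon triangulates the plane. Each triangle $T$ has its vertices on three distinct sides of a homothet $H_T$ with no core in its interior [7, 11]. Empty hexagons have bounded size, so these facts and the spanner theorem follow from their finite versions.

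Two of any three sides of a hexagon are nonadjacent. Hence the side length of $H_T$ is between $\frac12\operatorname{diam}T$ and $\operatorname{diam}T$.

### 3.1 Triangles

For $\tau\le\kappa$, call $T$ a *$\tau$-cap* if all its vertices are within $\tau\operatorname{diam}T$ of the line through one side of $H_T$. That side is the *orientation* of the cap, and we draw it at the bottom. The vertices $a,c,b$ then lie on the lower-left, bottom and lower-right sides, so
$$x_a<x_c<x_b,\qquad y_c<\min(y_a,y_b).$$
The longest side $ab$ is the *base*, and has slope $O(\kappa)$. The other two sides have slope at most $\sqrt3$ in absolute value.

Call $T$ *round* if it is not a $\kappa/2$-cap. Call it a *needle* if the ratio of its shortest to its longest side, its *weight*, is at most $\delta$. A needle has one short side and two long sides.

The two *diamonds* of an edge $e$ are the isosceles triangles with base $e$ and base angle $\varphi$. A diamond is *empty* if it has no core in its interior.

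**Lemma 3.**

(a) *If a diamond of $e$ is not empty, the triangle on that side of $e$ is a $\kappa/2$-cap with base $e$. The diamond above the base of a $\kappa$-cap is empty.*

(b) *Both diamonds of each long side of a round needle are empty. The angles at its short side lie in $[\varphi,\pi-\varphi]$.*

(c) *The angles of a round triangle that is not a needle are bounded below in terms of $\kappa$ and $\delta$.*

(d) *If $T'$ is the triangle above the base of a $\kappa$-cap $T$, then $H_{T'}$ does not reach below $H_T$. In particular, no edge is the base of two $\kappa$-caps.*

*Proof.* Let $e$ be a side of $T$, and suppose the apex of one of its diamonds is outside $H_T$. The line through some side of $H_T$ separates this apex from $e$. It meets both legs of the diamond, so both ends of $e$ are within $O(\varphi)|e|$ of it.

The third vertex of $T$ is also within $O(\varphi)|e|$ of that line in two situations: when it lies on the diamond's side of $e$, and when $T$ is a needle with long side $e$. This gives the first statements of (a) and (b).

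The diamond above the base of a cap lies in $H_T$, which finishes (a). The angle bound in (b) holds because the third vertex is not inside a diamond of the longest side. Part (c) follows by compactness, since three distinct collinear boundary points of a hexagon lie on one side.

For (d), consider the outer normal of any side other than the bottom. The vertex $c$ is strictly behind at least one of $a,b$ in that direction. Since $a,b\in H_{T'}$, the point $c$ strictly satisfies five of the six inequalities defining $H_{T'}$. It is not interior to $H_{T'}$, so it lies on or below the bottom line of $H_{T'}$. ∎

### 3.2 Cells

Link two round needles if they share an edge that is a long side of both. This partitions the round needles into maximal *chains*. Chains are finite, because the short side of a needle joins two real cores. We group the triangles into three kinds of *cells*.

**Strips.** Cut each chain of total weight at least $\delta$ into consecutive pieces of weight in $[\delta,3\delta]$, called *heavy strips*. A chain of smaller weight is a *light strip*, unless it consists entirely of $\kappa$-caps, in which case it is *discarded*.

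**Flat cells.** The $\kappa/2$-caps and the needles of discarded chains are *flat*. Make one flat triangle a child of another if they have the same orientation and the base of the first is a non-base side of the second. Each resulting tree is a *flat cell*.

A flat cell is bounded above by the base of its root, called the *lid*. It is bounded below by an $x$-monotone path with slopes in $[-\sqrt3,\sqrt3]$, called the *floor*. Widths strictly increase towards the root and edge lengths are bounded, so the cell is finite. Under any base $ab$ in the cell, the floor has length at most $2|ab|$, and its highest inner vertex is the third vertex $c$ of the cap.

**Fat triangles.** Every remaining triangle is round and not a needle. It forms a cell by itself.

An edge between two cells is a *border*. Write the long sides of a strip in order as $e_i=a_ib_i$, $0\le i\le k$, so that one endpoint changes at each step. We call $e_0,e_k$ the *ends* of the strip, and the paths $(a_i)$ and $(b_i)$ its *side chains*.

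**Lemma 4.**

(a) *In a strip, $|a_ia_0|$ and $|b_ib_0|$ are $O(\delta)|e_0|$. All edges of both side chains advance across $e_0$ in the same direction, at angle at least $3\varphi/4$ to its line. In a heavy strip their total advance is $\Omega(\varphi\delta)|e_0|$.*

(b) *No end of a light strip is a lid.*

(c) *A floor edge of one flat cell that is the lid of another makes angle $60^\circ-O(\kappa)$ with the horizontal of the first.*

*Proof.* (a) Sum the weights to get the first claim. Thus all $e_i$ have direction within $O(\delta)$ of $e_0$. Each needle lies on the same side of the directed long side preceding it, so the rest follows from Lemma 3(b). In particular, a strip cannot close up into a cycle.

(b) Suppose $e_0$ is the base of a flat triangle $T_0$. By maximality of the chain, $T_0$ is not a round needle, so it is a $\kappa/2$-cap. By (a), every vertex of the strip is at height at most $(\kappa/2+O(\delta))|e_0|$ above the bottom of $H_{T_0}$.

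Apply Lemma 3(d) successively along the strip. The hexagon of the $i$-th needle does not reach below $H_{T_0}$, so that needle is a $\kappa$-cap. It lies above $e_{i-1}$, so its base is $e_i$, and the induction continues. Hence the chain was discarded, a contradiction.

(c) A lid is within angle $O(\kappa)$ of a side direction of the hexagon. If this direction were horizontal, the cap beneath the edge would belong to the first cell. ∎

### 3.3 Active edges

Fix a flat cell. For a floor vertex $v$, let $\ell(v)$ be the largest length of a floor edge at $v$, and put
$$I_v=[y_v-\psi\ell(v),\,y_v+\psi\ell(v)].$$
The *range* of a cap $acb$ of the cell is the interval $(y_c,\min(y_a,y_b))$. Its base is *clear* if some level $y^*$ in its range lies in no $I_v$, where $v$ runs over the floor from $a$ to $b$ inclusive.

A *chord* is a clear base with no clear ancestor. Replacing the floor under each chord by the chord gives the *upper floor*.

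**Lemma 5.** *If $e$ is the lid, the upper floor has total vertical variation $O(\kappa)|e|$.*

*Proof.* The upper floor arises from $e$ by repeatedly replacing a non-clear base by the other two sides of its cap. Each replacement increases the variation by twice the length of the range.

Every level in such a range lies in $I_v$ for some $v$ in the horizontal span of the cap. Caps whose ranges contain a given level have interior-disjoint spans, so at each level a vertex is charged at most twice. The total increase is therefore at most $4\sum_v|I_v|=O(\psi)|e|$. The initial variation is $O(\kappa)|e|$. ∎

Mark one end of each light strip. The *active* edges are the chords, together with all borders that are neither lids nor marked ends.

**Proposition 6.** *The active edges between real cores form an $O(1)$-spanner of the real cores.*

*Proof.* A *route* is a sequence of cores. A step of a route that is not an active edge is a *jump*. We claim that the ends of every Delaunay edge $e$ are joined by a route of length $O(|e|)$ whose jumps total $O(\kappa)|e|$. This is trivial for active edges. We treat the others in order.

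1. For a marked end, use the other end of its strip, which is active by Lemma 4(b), and two jumps of length $O(\delta)|e|$.
2. For a lid, follow the upper floor, using item 1 for marked ends and jumping over lids of other cells. By Lemmas 4(c) and 5, those lids have total length $O(\kappa)|e|$.
3. For an edge inside a flat cell, follow the floor beneath it. For an edge inside a strip, jump to an end of the strip. The edges followed are borders, which already have routes.

By the spanner theorem of [4], any real cores $p,q$ are joined by a route of length at most $t_1|pq|$, with $t_1=O(1)$, whose jumps total $O(\kappa)|pq|\le|pq|/2$. The route is too short to reach a dummy. Induction on $|pq|$ gives stretch $2t_1$. ∎

## 4. Rooms

**Proposition 7.** *The plane can be subdivided by segments, called walls, into convex polygons, called rooms, with the following properties. Each room contains exactly one core, its anchor, which is one of its corners.*

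- **(R1)** *Each room contains a disk of radius $\gtrsim$ its diameter. Its angle at the anchor is bounded away from $\pi$.*
- **(R2)** *If $x$ is in a room with anchor $a$, then $|xa|\lesssim h(x)$.*

*Each active edge $ab$ has a couple: two rooms, anchored at $a$ and $b$, that share a side called their door.*

We will also use details of the following construction.

### 4.1 Roofs

A *roof of height $\tau$* on an edge $e$ consists of the two legs of an isosceles triangle with base $e$ and height $\tau|e|$.

- A lid gets a roof of height $\alpha$, on the side away from its flat cell.
- A marked end gets a roof of height $3\beta$, on the side away from its strip.
- Every other border gets roofs of height $\beta$ on both sides. The short diagonal cuts the resulting rhombus into the couple of that edge.

These cases are exclusive by Lemmas 3(d) and 4(b). By Lemma 3(a,b), every roof lies in an empty diamond. So every point $x$ of a roof or rhombus on $ab$ has $h(x)\gtrsim\operatorname{dist}(x,\{a,b\})$. In particular, the halves of the rhombi satisfy (R1) and (R2).

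*Adjust* each cell by replacing each border with its roof, or with the nearer roof if there are two. The descriptions below show that the adjusted cells are simple polygons with their original orientations. Hence they tile the plane together with the rhombi. For $x$ in an adjusted cell,
$$h(x)\gtrsim\operatorname{dist}(x,\text{ cores that are vertices of the cell}). \tag{3}$$
Indeed, the segment from $x$ to its nearest core either ends at such a vertex or crosses a roof of the cell.

### 4.2 Cutting cells into rooms and yards

A *yard* is a region bounded by two paths with the same ends:

- the *ground*, an $x$-monotone polygonal path whose segments make angle at least $\varphi/2$ with the vertical;
- the *ceiling*, a convex polygonal arc above the ground.

We require:

**(Y)** The distance from a ground point to the ceiling is $\gtrsim$ its horizontal distance to the nearer end of the ground.

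**Fat triangles.** Join the centroid to the three roof apexes. By Lemma 3(c) and (3), this gives three rooms satisfying (R1) and (R2).

**Strips.** Draw $e_0$ vertically, and join the apexes $m,m'$ of the two end roofs by a *cross-cut*. It has length $\gtrsim|e_0|$, advances in the same direction as the side chains, and makes angle at least $\varphi/2$ with the vertical. For a heavy strip this follows from Lemma 4(a), since $\alpha\ll\varphi\delta$. For a light strip, the two roofs add about $3\beta|e_0|-\beta|e_0|$ to the advance.

If a side chain is a single core, its half of the strip is a triangular room. Otherwise that half is a yard. Its ground is the side chain with its roofs, and its ceiling is, say, $a_0mm'a_k$. The sides of this ceiling are within $O(\delta)$ of vertical, so (Y) holds.

**Flat cells.** Put a roof of height $2\beta$ above each chord. It lies in an empty diamond by Lemma 3(a). The region between the roofs of the upper floor and the height-$\alpha$ roof of the lid is the *upper yard*.

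Here (Y) holds because the upper floor lies on or below the lid and its roofs have height at most $3\beta\ll\alpha$, except on lids of other cells. Such a lid $g$ is steep by Lemma 4(c), so its midpoint is at least $|g|/4$ below our lid.

It remains to treat the region under the roof of a chord $e=ab$, with level $y^*$. Let $m^-$ and $m^+$ be the points at heights $\beta|e|$ and $2\beta|e|$ over its midpoint. Let $g=av$ be the first floor edge under $e$, and let $n$ be the apex of its roof. Since $e$ is clear, $g$ leaves $a$ at angle at least $\psi/2$ below $e$.

Let $z$ be the point at distance $\psi^2|g|$ from $a$, at angle $\psi/8$ below $e$. It is at least $\psi|g|/2$ above $y^*$. Since $\alpha\ll\psi^3$, it also lies above the line $vn$. Define $v',n',z'$ symmetrically at $b$. Create four rooms:
$$azn,\qquad bz'n',\qquad azm^-m^+,\qquad bz'm^-m^+.$$
The last two are the *chord rooms*. They form the couple of $e$, with door $m^-m^+$.

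These rooms are convex and satisfy (R1). We check (R2) for the rooms at $a$, using (3).

- Floor vertices to the left of $a$ are separated from both rooms by an angle $\gtrsim1$ at $a$.
- Floor vertices to the right of $a$ are at distance $\gtrsim|g|$ from $azn$.
- A point $x$ of the chord room is $\gtrsim|xa|$ above $y^*$, while the floor vertices strictly between $a$ and $b$ are below $y^*$. The vertices from $b$ onwards are at distance $\gtrsim|e|$.

What remains is the *lower yard* of $e$, with ceiling $zm^-z'$. Its ground consists of the *ramp* $znv$, the roofs from $v$ to $v'$, and the ramp $v'n'z'$. The yard has convex corners at $n$ and $n'$.

Property (Y) holds for the following reasons. Between $v$ and $v'$ the ground is below $y^*$. At horizontal distance $s$ from its nearer end, the ceiling is $\gtrsim s$ above $y^*$. The ramps leave the ceiling at angle $\Omega(\psi)$.

### 4.3 Cutting yards into rooms

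The cores on the ground divide it into *links*, each a roof or a ramp. Let $w$ be the horizontal width of the ground, and choose a link containing its middle $x$-coordinate.

1. If the left end of the link is not an end of the ground, shoot a ray from it to the ceiling, leaning $\varphi/4$ to the left of vertical.
2. Do the same at the right end, leaning to the right.
3. If the link is a ramp, the middle region is a room. If it is a roof, split the middle region into two rooms by a vertical ray from the apex $m$. In the first step in a half-strip, aim this ray at the midpoint of the cross-cut instead; it is then within $O(\delta)$ of vertical.
4. Recurse in the yards cut off on the left and right.

The rays are steeper than the ground by angle at least $\varphi/4$. So the new regions are yards, and (Y) holds with a constant independent of the depth of recursion. The rooms are convex, each contains one core, and the angle there is at most $\pi-\varphi/4$.

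Each new yard lies between two lines converging upwards at angle $\Omega(\varphi)$. Thus every yard other than an initial half-strip has diameter $\lesssim w$.

*Proof of (R1).* In the first step in a half-strip, each room contains $m$ and half the cross-cut, and so is fat. In any other step, it suffices to show that the room has area $\gtrsim w^2$.

Suppose the link is a roof. Its apex is at horizontal distance $\gtrsim w$ from both ends of the ground, so the splitting ray has length $\gtrsim w$ by (Y). If the link has width at least $w/10$, this ray and the anchor span the required area. Otherwise the leaning ray also has length $\gtrsim w$, and the two rays span it.

A chosen ramp has width at least $w/2$, and (Y) applied at its middle vertex gives the required area.

*Proof of (R2).* Let $x$ be in the room anchored at the left end $c$ of a roof, and let $v\ne c$ be a vertex of the cell. If $v$ is on the opposite side chain of a strip, its distance from $x$ is $\gtrsim$ the diameter of the strip. Otherwise there are two cases.

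- If $v$ is to the left of $m$, the direction from $c$ to $v$ is outside the room's angle at $c$ by a margin $\gtrsim1$. So $|xv|\gtrsim|xc|$.
- If $v$ is to the right of $m$, the same holds at $m$. So $|xv|\gtrsim|xm|+|mv|\gtrsim|xc|$, because $|mv|\ge h(m)\gtrsim|mc|$.

Now apply (3). The room over a ramp $znv$ has diameter $\lesssim|av|$ and is at distance $\gtrsim|av|$ from $a$ and all earlier floor vertices. Later vertices are separated from it by an angle at $v$. This proves Proposition 7. ∎

We record three consequences of the construction for a lower yard. Put $\Delta=zm^-z'$.

- **(L1)** The triangle $\Delta$ lies in the yard, above $y^*$, and its sides have slopes $O(\kappa)$. Its union with the two chord rooms is convex.
- **(L2)** A core $c$ on the ground has $\operatorname{dist}(c,\Delta)\gtrsim\ell(c)$. A point $x$ of the link over a floor edge $g$ has $\operatorname{dist}(x,\Delta)\gtrsim|g|$ if the link is a roof, and $\operatorname{dist}(x,\Delta)+h(x)\gtrsim|g|$ if it is a ramp.
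- **(L3)** A room of the yard with anchor $c$ lies within distance $O(\ell(c))$ of the upward cone at $c$ of half-angle $\varphi$.

Let $\rho_B$ be the distance from a core $B$ to the nearest other core. By (R1) and (R2), there is $\theta>0$, depending only on $\kappa,\dots,\beta$, such that within distance $\theta\rho_B$ of $B$ the subdivision is a fan of sectors with angles in $[\theta,\pi-\theta]$. We set $D=\lceil2\pi/\theta\rceil$.

## 5. Three rooms per anchor

Each wall is either a *ray* of Section 4.3, specified by its start and direction, or a *segment* between two nodes. A node is a core or a *free node*: an apex, a centroid, or one of the points $z,z',m^\pm$.

**Perturbations.** Suppose we move each free node $x$ by at most $\eta h(x)$, turn each ray by at most $\eta$, and move the ends of the walls at each core $B$ by at most $\eta\rho_B$. We then shoot the rays again in their original order.

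The line of a wall depends only on its own nodes and direction, so errors do not accumulate. Outside the disks of radius $\theta\rho_B/2$, a wall moves near $x$ by $\lesssim\eta h(x)$. The angles and clearances used in Section 4 are $\gtrsim1$ and $\gtrsim h(x)$, with constants independent of $\eta$. So the construction and its estimates persist outside these disks.

We now rebuild the fan inside the disk of each real core $B$. First return $B$ to its true position in $P$. Let $A_1,\dots,A_D$ be the sequence defining $r(B)$. By (1), $|BA_1|\le\lambda\rho_B$. While $B$ has at least four rooms, apply the following step, using $A=A_1,A_2,\dots$ in turn.

**Splitting step.** Let the sector angles at $B$ lie in $[\theta,\pi-\theta]$, and measure directions from $\overrightarrow{BA}$. There are three consecutive walls with directions $w_-<w_0<w_+$ such that
$$w_+,\ -w_-\in[\theta/3,\ \pi-\theta/3].$$
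To see this, if some wall is within $\theta/3$ of direction $0$, take it as $w_0$. Otherwise take the two walls around direction $0$ and one of their two outer neighbours. These neighbours are distinct and differ by at most $2\pi-\theta$, so one of them qualifies.

Let $w_{++}$ follow $w_+$ and let $w_{--}$ precede $w_-$. Then $w_{++}-w_{--}\le2\pi$. Choose
$$b_+\in\bigl(\max(0,w_{++}-\pi),\,w_+\bigr),\qquad a_+\in\bigl(w_+,\,\min(\pi,w_0+\pi)\bigr),$$
with $b_+$ at distance $\theta/100$ from the lower end of its interval and $a_+$ at that distance from the upper end of its interval. The ray from $B$ in direction $b_+$ meets the ray from $A$ in direction $a_+$ at a new free node $m_+$. Define $m_-$ symmetrically.

The quadrilateral $Bm_+Am_-$ is convex. Its angle at $A$ is $|w_0|+\theta/50$. Its angle at $B$ is at most $\pi-\theta+\theta/50$, because at most one of $w_{++}$ and $-w_{--}$ exceeds $\pi$. Cut it along $m_+m_-$ into a new couple, anchored at $B$ and $A$.

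Restart the walls $w_-,w_0,w_+$ at $m_-,A,m_+$ respectively. A ray keeps its direction. A segment keeps its far end, and so turns by $\lesssim\lambda$. Up to this error:

- the room between $w_0$ and $w_+$ is now anchored at $A$, with angle $a_+-w_0$ there and angle $\pi-(a_+-w_+)$ at $m_+$;
- the room between $w_+$ and $w_{++}$ has angle $w_{++}-b_+$ at $B$ and angle $\pi-(w_+-b_+)$ at $m_+$.

The other side is symmetric. All these angles are bounded away from $0$ and $\pi$ in terms of $\theta$. So the rooms remain convex and fat. The rooms of $A$ stay at distance $\gtrsim|AB|$ from $B$, and conversely. Now $A$ has three rooms, and $B$ has one fewer than before.

The next step uses a smaller value of $\theta$. There are fewer than $D$ steps, and each occurs at a scale smaller by a factor of at least $1/\lambda$. So a sufficiently small $\lambda$ works for all of them.

From now on, the *anchors* are the cores and the points $A_i$ that were used, and $h$ is the distance to the nearest anchor. Properties (2), (R1), (R2) and (L1)–(L3) still hold, with $\ell(A_i)=\ell(B)$. The union of a couple that does not come from a chord is convex.

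Every anchor in $P$ has exactly three rooms. By (R2), rooms with dummy anchors contain no points of $P$. We dissolve couples with a dummy anchor into separate rooms.

**Lemma 8.** *Joining the two anchors of every couple gives a graph of stretch $\lesssim1$ on the anchors in $P$.*

*Proof.* The couple created with $A_i$ finally joins it to $B$ or to some $A_j$ with $j>i$. So $A_i$ reaches $B$ by a path of length $O(|A_iB|)$. The geometric decay of these distances handles pairs of anchors belonging to one core. For different cores, use (1) and Proposition 6. ∎

## 6. Paths through the rooms

We use the remaining freedom to perturb in order to keep the walls away from certain points of $P$. Let $L\ge2$ be the constant specified in (6) below; it depends only on (R1), (R2) and (L1)–(L3). Let $L'\gg L$.

### 6.1 Fixing the free nodes

We place the free nodes so that no non-anchor point of $P$ lies on a segment wall and, for all $p\in P$,
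$$
\begin{aligned}
|px|&\gtrsim h(p)&&\text{for every free node }x,\\
\operatorname{dist}(p,\omega)&\gtrsim h(p)&&\text{for every segment wall }\omega\text{ with }|\omega|\le L'h(p).
\end{aligned}\tag{4}
$$

Only finitely many nodes matter. Place them in order of increasing $h$, each within a small disk of radius $\asymp h(x)$. When the second end $x$ of a wall $\omega$ is placed, we have $|\omega|\asymp h(x)$. By (2), only $\lesssim1$ points $p$ can violate the conditions for $x$ and its walls.

The first end of $\omega$ is already at distance $\gtrsim h(p)$ from each such $p$. So $p$ forbids only a small disk and thin strips of positions for $x$. If the constants in (4) are small enough, these do not cover the available disk. Exact incidences forbid only finitely many further lines.

By (4), the points of $P$ in a couple are at distance $\gtrsim$ its diameter from the line of its door.

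### 6.2 Lanes

A polygonal path is *chord-arc* if, for any two points on it, vertices or not, the subpath between them has length $\lesssim$ their distance. Such a path is simple.

Let $R$ be a room with anchor $a$, and let $f(x)$ be the coordinate of $x-a$ along the bisector of its angle at $a$. Then $f(x)\asymp|xa|\asymp h(x)$ on $R$.

**Lemma 9.** *Fix a constant $\mu>0$. For every $X\subseteq(P\cap R)\setminus\{a\}$ there is a chord-arc path starting at $a$ with vertex set $X\cup\{a\}$. It remains chord-arc when extended by any path along which $f$ increases at rate at least $\mu$.*

We call this path a *lane*, and its last vertex its *tip*.

*Proof.* By (2), at most $K_1\lesssim1$ points of $X$ have $f$ in any interval $[s,2s]$. Sort $X$ by $f$, and start a new *block* whenever consecutive values have ratio greater than $1+1/(2K_1)$. A block has at most $K_1$ points, and its values are within a factor 2. Along any segment from $a$ or from one block to a later block, $f$ increases at rate $\gtrsim1$.

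For each block, choose a direction $\nu$ whose angle with the bisector is small compared with this rate and with $\mu$, and such that $|\langle p-q,\nu\rangle|\gtrsim|pq|$ for all $p,q$ in the block. This is possible because there are at most $K_1^2$ pairs. Visit the blocks in order, traversing each in its direction $\nu$.

Let $x$ precede $y$ on the extended path. If the subpath between them contains no whole edge joining two blocks, it advances at rate $\gtrsim1$ in a single direction. Otherwise $|xy|\ge f(y)-f(x)\gtrsim f(y)$, while the whole path up to $y$ has length $\lesssim f(y)$ by a geometric sum. ∎

### 6.3 Tracks of couples

For a couple, let $U$ be the union of its rooms, together with $\Delta$ in the case of a chord. This set is convex.

Let $R$ be one of the two rooms, and let $f_0$ be the distance to the door line. On the part of $U$ on $R$'s side of that line, $f+f_0\asymp\operatorname{diam}U$. So the projective map
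$$x\mapsto\frac{x-a}{f(x)+f_0(x)}$$
is bi-Lipschitz there, up to scaling, and it preserves segments. In the image, $f/(f+f_0)$ is linear and is constant on the door line. Apply Lemma 9 in the image to all non-anchor points of $P\cap R$.

This gives a lane in each room, with tips $u$ and $u'$. We join the tips by a *bridge*.

- If the segment $uu'$ meets the door, it is the bridge.
- Otherwise the couple belongs to a chord and $uu'$ passes below $m^-$. The bridge is then the upper convex hull, from $u$ to $u'$, of the points of $P$ in the triangle $um^-u'$. All points of $P$ on it count as vertices.

In the second case, measure slopes with the door vertical. All slopes of the bridge lie between those of $m^-u'$ and $um^-$. These lie between the slopes of $m^-z'$ and $zm^-$, so they are $O(\kappa)$.

In both cases, each bridge edge lies on a line meeting the door line inside $U$ at angle $\gtrsim1$. So, for a suitable constant $\mu$, each half of the bridge is an extension permitted by Lemma 9. In the second case the same is true of any segment from a tip into its half of the triangle. Hence the triangle contains no other lane vertex, and the inner vertices of the bridge lie in $\Delta$.

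The two lanes and the bridge form the *track* of the couple. It is chord-arc: each half is, and from any point $x$ on it the length to the door line is $\lesssim f_0(x)$, by the last sentence of Section 6.1.

In the second case, let $\Gamma$ be the part of the bridge in $\Delta$. Extend the first and last edges of the bridge to obtain the graph of a concave function $F$ with slopes $O(\kappa)$. The extensions lie above the ceiling of the lower yard. Together with the definition of the bridge, this gives:
$$\text{every point of }P\text{ in the lower yard is a bridge vertex or lies strictly below }F. \tag{5}$$

### 6.4 Fixing the rays

The tracks of couples do not depend on the final directions of the rays. We now fix these directions, in their original order.

Over the permitted directions, the length of a ray varies only by a constant factor, by (Y) and the diameter bound for yards. The value of $h$ at its end is comparable to this length. So by (2), only $\lesssim1$ points $p\in P$ are within $h(p)/2$ of a possible end. Call them *critical* for the ray.

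For a ray in a lower yard that has a curve $\Gamma$, we declare further points critical. These are the points $p\in P$ in the yard with $\operatorname{dist}(p,\Gamma)\le Lh(p)$ that lie within $\varepsilon h(p)$ of a possible position of the ray, where $\varepsilon$ is a small constant.

Again there are $\lesssim1$ of them. Let $o$ be the start of the ray, and put $s=|op|+h(o)$ and $d=\operatorname{dist}(o,\Gamma)$. By (R1) and (R2), $h(p)\asymp s$, so $d\lesssim s$. By (L2), $h(o)\lesssim d$. The ray is nearly vertical and $F$ is nearly horizontal, so (5) gives $|op|\lesssim d+\varepsilon s$. Thus $s\asymp d$, and (2) applies.

Each critical point is at distance $\gtrsim h(p)$ from the start of the ray, by (4). We can therefore choose a direction that misses every critical $p$ by $\gtrsim h(p)$ and passes through no non-anchor point of $P$.

**Lemma 10.** *There is a constant $\sigma>0$ such that, for each non-anchor $p\in P$, the disk $Z_p$ of radius $\sigma h(p)$ about $p$ has these properties.*

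(a) *It meets at most one wall and at most two rooms.*

(b) *If $\operatorname{dist}(p,\Gamma)\le Lh(p)$, it meets neither the ground nor a ray of the lower yard containing $\Gamma$.*

*Proof.* (a) For some constant $\sigma_0$, no wall ends within $\sigma_0h(p)$ of $p$. Walls meeting that larger disk therefore cross it completely and are disjoint in it. If two of them met $Z_p$, two consecutive ones would. The convex room between these would have ratio of inradius to diameter $O(\sigma/\sigma_0)$, contradicting (R1) for small $\sigma$.

(b) If $Z_p$ met a ground segment $\omega$, then (L2) would give $|\omega|\le L'h(p)$, contradicting (4). If it met a ray, then $p$ would lie in the yard by (a), and so would be critical for that ray. ∎

### 6.5 The remaining tracks

In each room that is not in a couple and has its anchor in $P$, take a lane through all its points of $P$ that are not on a bridge. This is the *track* of the room. By (5) and convexity, it avoids the bridges. Every point of $P$ now lies on a track, and tracks meet only at anchors.

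Suppose a room $R$ of a lower yard, with anchor $c$, contains bridge vertices. Choose one, $u_R$, and put $d_R=\operatorname{dist}(c,\Gamma)$. By (L2), (L3) and (5), all of $P\cap R$ is within distance $\lesssim d_R$ of $c$. By (R2), every bridge vertex in $R$ has $h\asymp d_R$. Consequently there is a constant $L$ such that
$$\operatorname{dist}(x,\Gamma)\le\tfrac12Lh(x)\quad\text{for all }x\in\operatorname{conv}(P\cap R)\text{ with }f(x)\ge f(u_R)/4. \tag{6}$$
As promised, $L$ depends only on (R1), (R2) and (L1)–(L3).

Call $R$ *low* if all vertices of its lane have $f<f(u_R)/4$, and *high* otherwise. If $R$ is low, extend its track by an edge from the tip to $u_R$. By Lemma 9 it remains chord-arc.

**Lemma 11.** *Each disk $Z_p$ meets at most two tracks. If it meets a room $R$ of a lower yard whose curve satisfies $\operatorname{dist}(p,\Gamma)\le Lh(p)$, it meets only the tracks of $R$ and of the chord.*

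*Proof.* In the second situation, Lemma 10 shows that the only wall $Z_p$ can meet is on the ceiling. So $Z_p$ lies in $R$ and at most one chord room. This covers every disk that meets some $\Gamma$. Any other disk meets only the tracks of its at most two rooms. ∎

## 7. Joining nearby tracks

Let $C_0$ be a common chord-arc constant for the tracks. Call an ordered pair $(p,q)$ of distinct points of $P$ *close* if
$$10(C_0+1)|pq|\le\sigma h(p).$$
Let $E_{pq}\subset Z_p$ be the closed disk of radius $(C_0+1)|pq|$ about $p$.

**Lemma 12.** *Let $(p,q)$ be close and not on a common track, with $p$ on $\gamma$ and $q$ on $\gamma'$. Then $E_{pq}$ contains no vertex shared by two tracks. It contains a segment from a vertex of $\gamma$ to a vertex of $\gamma'$ whose interior meets no track.*

*Proof.* The disk contains no anchor. If it contained $u_R$ for a low room $R$, then $p,q\in Z_{u_R}$. But for small $\sigma$, all points of $P$ in $Z_{u_R}$ lie on the chord's track. This proves the first claim.

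By Lemma 11, only $\gamma$ and $\gamma'$ meet the disk. Call a segment *free* if it joins them and its interior meets neither. The segment $pq$ contains a free segment $xy$, with $x\in\gamma$ and $y\in\gamma'$. Let $x'$ be the first vertex on the way from $x$ to $p$ along $\gamma$, and define $y'$ similarly. By the chord-arc property, $x',y'\in E_{pq}$. Everything below takes place in the convex hull of $x,x',y,y'$.

If $x$ is not a vertex, slide it towards $x'$ until $xy$ first contains a vertex other than $y$. Until then the segment stays free, since an edge entering the swept triangle would have an endpoint in it. Now pass to a free subsegment. Each of its ends is a vertex or one of $x,y$.

If the end on $\gamma$ is still not a vertex, then it is $x$ and the other end is a vertex, and we continue sliding. All later stops lie on lines through two vertices, so the process ends with a vertex of $\gamma$. If the other end is not yet a vertex, repeat with the roles exchanged. The end on $\gamma$ remains a vertex throughout. ∎

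**Rungs.** Process the close pairs that are not on a common track in order of increasing distance. If no earlier rung meets $E_{pq}$, add the segment of Lemma 12 as a *rung*. Rungs are pairwise disjoint.

An earlier rung meeting $E_{pq}$ has length at most $2(C_0+1)|pq|$. It therefore lies in $Z_p$, and by Lemma 11 it joins $\gamma$ to $\gamma'$. In either case, the chord-arc property gives:
$$\text{every close pair }(p,q)\text{ is joined by a path of length }\lesssim|pq|. \tag{7}$$

**Legs.** Let $R$ be a high room and write $u=u_R$. We claim that its lane has a vertex $w$ with $f(w)\ge f(u)/4$ such that $uw$ meets the lane only at $w$.

Go straight from $u$ towards any lane vertex with $f\ge f(u)/4$, and let $y$ be the first point of the lane reached. If $y$ is a vertex, take $w=y$. Otherwise let $y'$ be an end of its edge with $f(y')\ge f(y)$. Rotate the ray $uy$ towards $y'$, and take the first lane vertex met in the triangle $uyy'$, choosing the nearest to $u$ in case of a tie. This proves the claim.

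By (5), the interior of $uw$ meets no track. If no rung meets the closed segment $uw$, add it as a *leg*. If a rung does meet it, let $(p,q)$ be the pair that created the rung. By (6), $\operatorname{dist}(p,\Gamma)\le Lh(p)$, so by Lemma 11 this rung already joins the track of $R$ to the chord's track.

Thus, for every low or high room $R$:
$$\text{the track of }R\text{ is joined to the chord's track within distance }\lesssim d_R\text{ of its anchor.} \tag{8}$$

## 8. Proof of Theorem 1

Let $G$ be the union of the tracks, rungs and legs. Its vertex set is $P$.

**Planarity.** Tracks are simple and meet only at common vertices. The interiors of rungs and legs avoid all tracks. Rungs are pairwise disjoint, legs avoid rungs, and different legs lie in the interiors of different rooms.

**Degree.** An anchor has at most one edge for each of its three rooms, and has no rung or leg. The vertex $u_R$ of a low room has two bridge edges and one lane edge; it has no leg, and no rung by Lemma 12. Every other vertex lies on one track and on at most one rung or leg. So the maximum degree is at most 3.

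**Stretch.** The track of a couple has length $\lesssim$ the distance between its anchors. By Lemma 8, any two anchors in $P$ are joined in $G$ with stretch $\lesssim1$.

Every $p\in P$ reaches an anchor by a path of length $\lesssim h(p)$. For a lane vertex this follows from Lemma 9 and (R2). For an inner bridge vertex in a room $R$, it follows from (8), the chord-arc property, and $h(p)\asymp d_R$.

Now let $p,q\in P$ be distinct. If the pair is close, apply (7). Otherwise $h(p)\lesssim|pq|$, and so $h(q)\le h(p)+|pq|\lesssim|pq|$. Hence $p$ and $q$ reach anchors by paths of length $\lesssim|pq|$. These anchors are at distance $\lesssim|pq|$, so they are joined by a path of length $\lesssim|pq|$. All constants are independent of $P$. ∎
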